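# Bimeromorphic maps of compact complex threefolds factor strongly

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bimeromorphic map between compact complex manifolds of dimension three is a sequence of smooth blowups followed by a sequence of smooth blowdowns. The centers can be kept away from the open set where the map is already an isomorphism. No algebraicity or Kähler hypothesis is needed. This settles the strong factorization problem for compact complex threefolds, extending the projective case recently obtained by Tschinkel and Zhang. In higher dimensions the problem remains open; there we prove only that toric and toroidal maps factor strongly up to an isomorphism in codimension one.

---

Any two bimeromorphic compact complex surfaces become isomorphic after points are blown up on each of them. The strong factorization problem, which goes back to Hironaka [Hir], asks for the same picture in higher dimensions, with blowups along submanifolds. The formulation in [AKMW, Conjecture 0.2.1] also requires the centers to avoid the open set on which the map is an isomorphism. The weak version allows blowups and blowdowns in any order. It is known in all dimensions, both for algebraic varieties in characteristic zero and for compact complex manifolds [AKMW].

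The strong version has been much harder. Karu [Kar], building on work of Christensen and Cutkosky, proved its local form along a valuation. Adiprasito and Pak [AP] proved a weighted toric form. Tschinkel and Zhang [TZ] have now proved the toric case in dimension three. With Cutkosky's toroidalization theorem [Cut], this gives strong factorization for projective threefolds. We use both theorems and reprove neither. We know of no earlier proof for threefolds that are not bimeromorphic to projective ones.

There are two usual ways to carry such a theorem into analytic geometry, and neither applies directly. One is to transfer a functorial algorithm, as Abramovich and Temkin [AT] do for weak factorization; but Cutkosky's theorem is not functorial. The other is to algebraize near the locus being modified; but a modification along a curve can carry transcendental moduli, and need not be algebraic even over a small ball. Our method is to make the two threefolds agree near every exceptional divisor that dominates a curve. What is left of the problem lies away from these moduli, and can be transplanted into a projective threefold.

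Section 1 fixes terminology and states the results we quote. The main theorems are stated in Section 2 and proved in Section 6. Section 3 treats cone complexes and the projective case. The core arguments are in Sections 4 and 5, and Section 7 contains comments and credits.

## 1. Definitions and notation

A *threefold* is a compact connected complex manifold of dimension three. A *modification* is a holomorphic bimeromorphic map. The prime divisors contracted by a modification of threefolds are the components of its Jacobian divisor, and it is an isomorphism over the complement of their images. A *Zariski open* set is the complement of a closed analytic subset. "Snc" means simple normal crossings.

### Towers and roofs.

**Definition 1.1.** A *tower* $X'\to X$ is a finite composition of blowups along connected closed submanifolds of codimension at least two. It *avoids* an open set $U\subset X$ if no center meets the preimage of $U$. We then identify $U$ with that preimage.

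**Definition 1.2.** Let $\varphi\colon X\dashrightarrow Y$ be a bimeromorphic map of threefolds. Its *isomorphism locus* $\Omega(\varphi)$ is the set of points at which $\varphi$ is holomorphic with nonzero Jacobian.

By Zariski's main theorem and the proper mapping theorem, $\Omega(\varphi)$ is Zariski open and $\varphi$ maps it isomorphically onto a Zariski open subset of $Y$. We regard it as a subset of both threefolds.

**Definition 1.3.** Let $U\subset\Omega(\varphi)$ be dense and Zariski open. A *roof for $\varphi$ avoiding $U$* is a pair of towers $a\colon Z\to X$ and $b\colon Z\to Y$, both avoiding $U$, with $\varphi=ba^{-1}$.

To construct a roof we may first replace $X$ and $Y$ by any towers avoiding $U$.

**Definition 1.4.** Blowups of $X$ and of $Y$ are *matched* if their centers have the same intersection with $\Omega(\varphi)$. A center may be empty.

After matched blowups, the new isomorphism locus contains the preimage of the old one.

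### Cone complexes.

We use finite rational cone complexes in the sense of [KKMS, Chapter II]; fans are examples. A complex is *smooth* if every cone is generated by a basis of its lattice. The *star subdivision* of a smooth complex at a cone inserts the sum of that cone's primitive generators. A *blowup* of a smooth complex is the result of finitely many star subdivisions.

We use the standard dictionary of [KKMS]. A smooth variety with an snc divisor has a smooth cone complex. Proper birational toroidal morphisms onto it correspond to subdivisions of this complex. Star subdivisions correspond to blowups along closures of strata.

### Quoted results.

**(H) Principalization and embedded resolution** [Hir, BM]. A nonzero coherent ideal $I$ on a compact complex manifold becomes invertible, with snc zero set, on a tower whose centers lie over $V(I)$. A reduced hypersurface has a smooth strict transform on a tower whose centers lie over its singular locus. The latter tower can be chosen canonically, compatibly with isomorphisms between open subsets of the ambient manifolds that identify the hypersurfaces.

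**(W) Weak factorization** [AKMW, Theorem 0.3.1]. A bimeromorphic map of compact complex manifolds that is an isomorphism on $U$ is a composition of smooth blowups and blowdowns with centers disjoint from $U$.

**(S) Surfaces** [BHPV, Chapter III, §4]. A proper modification of smooth surfaces that is not an isomorphism over a point factors through the blowup of that point. A bimeromorphic map of compact smooth surfaces becomes an isomorphism after point blowups on both sides, away from its isomorphism locus.

**(C) Toroidalization** [Cut, Theorem 1.2]. Let $f\colon X\to Y$ be a birational morphism of smooth complex projective threefolds. Suppose that $D_Y$ and $D_X=f^{-1}(D_Y)$ are snc divisors and that $f$ is smooth outside $D_X$. Then there are towers over $X$ and $Y$, with centers in the preimages of these divisors and having normal crossings with them, such that the induced map is a morphism, toroidal for the preimages.

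**(TZ) Oda's conjecture in dimension three** [TZ, Theorem 2]. Two smooth fans with the same support, in a lattice of rank at most three, have a common blowup.

**(DP) Domination of fans** [DP]. Given a smooth fan and another fan with the same support, some blowup of the first refines the second. Applying this one cone at a time gives the same statement for subdivisions of a cone complex.

## 2. Main theorems

**Theorem 2.1.** *Let $\varphi\colon X\dashrightarrow Y$ be a bimeromorphic map of compact connected complex manifolds of dimension three, and let $U$ be a dense Zariski open set on which it is an isomorphism. Then $\varphi$ has a roof avoiding $U$. That is, there is a diagram*
$$X\xleftarrow{\ a\ }Z\xrightarrow{\ b\ }Y,\qquad \varphi=ba^{-1},$$
*in which $a$ and $b$ are finite compositions of blowups of points and smooth curves disjoint from $U$.*

The preparation on cone complexes also gives an elementary partial result in every dimension.

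**Theorem 2.2.** *Let $\Sigma$ be a smooth cone complex of any dimension and let $\Delta$ be a smooth subdivision of it. Then $\Sigma$ and $\Delta$ have blowups with exactly the same rays, which moreover agree on every cone of $\Sigma$ of dimension at most three.*

*In particular, any two smooth toric varieties whose fans have the same support have iterated smooth toric blowups that are isomorphic in codimension one.*

## 3. Cone complexes and the projective case

This section puts the algebraic input in the form we need. Control of the centers is essential, since the resulting towers will later be moved into a different manifold.

**Lemma 3.1.** *Let $\Delta$ be a smooth subdivision of a smooth cone complex $\Sigma$. Then $\Sigma$ and $\Delta$ have blowups that agree on every cone of $\Sigma$ of dimension at most three.*

*Proof.* The barycentric subdivision of $\Sigma$ is a blowup of $\Sigma$, and by (DP) some blowup of $\Delta$ refines it. It suffices to treat this new pair. We may therefore assume that any two cones of $\Sigma$ meet in a single common face.

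Run through the cones $\sigma$ of dimension at most three. At each one, apply (TZ) to the two current subdivisions of $\sigma$. Perform the resulting star subdivisions in the whole of the respective complexes.

We check that agreement on an earlier cone $\sigma'$ survives. Put $\tau=\sigma\cap\sigma'$. A cone $\rho$ of the common subdivision of $\sigma'$ is a sum $\rho_0+\rho_1$ of complementary faces, where $\rho_0=\rho\cap\tau$. All the new centers lie in $\sigma$. Their effect on $\rho$ is therefore to replace it by the cones $\rho_0'+\rho_1$, where $\rho_0'$ runs through the induced subdivision of $\rho_0$. That subdivision is the same on both sides, because the two sides now agree on $\sigma$. ∎

**Lemma 3.2.** *Let $\varphi\colon X\dashrightarrow Y$ and $U$ be as in Theorem 2.1. There is a tower $X'\to X$ avoiding $U$ such that the induced map $X'\to Y$ is holomorphic and $X'\setminus U$ is an snc divisor, possibly empty. The preimage of $U$ under $X'\to Y$ is $U$.*

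*Proof.* Take a weak factorization $X=V_0,\dots,V_l=Y$ as in (W). Suppose that a tower over $X$ avoiding $U$ maps holomorphically to $V_i$. If $V_i$ is a blowup of $V_{i+1}$, the tower also maps to $V_{i+1}$. If $V_{i+1}$ is a blowup of $V_i$, use (H) to principalize the pullback of the ideal of its center, which is trivial on $U$. The resulting tower maps to $V_{i+1}$.

After reaching $Y$, principalize the ideal of the complement of $U$. Finally, $U$ is dense in its preimage under $X'\to Y$, and is closed there because it is the image of a section. ∎

**Proposition 3.3.** *Theorem 2.1 holds when $Y$ is projective.*

*Proof.* By Lemma 3.2, choose a tower $Y_1\to Y$ that maps holomorphically to $X$. Then choose a tower $X_1\to X$ with a holomorphic induced map $f\colon X_1\to Y_1$. Both towers avoid $U$, and the complements of $U$ are snc divisors.

The threefold $Y_1$ is projective. Let $L$ be a line bundle on $X_1$ that is ample relative to $X$. Every fiber of $f$ lies in a fiber of $X_1\to X$, so $L$ is also $f$-ample. Hence $X_1$ is projective, and $f$ is algebraic by Chow's theorem.

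Apply (C) to $f$ and the complements of $U$. The resulting toroidal morphism corresponds to a smooth subdivision of a smooth cone complex of dimension at most three. Lemma 3.1 gives a common blowup of the two complexes, and hence a roof. All centers used lie in the complement of $U$. ∎

## 4. Agreement along a surface

We show that two models can be made to agree in a neighborhood of a divisor they share, without losing any agreement already obtained.

We need one standard fact about a tower $g\colon Y'\to Y$. A suitable positive combination $G_0$ of its exceptional divisors has $\mathcal O(-G_0)$ relatively ample. For a sufficiently large multiple $G$ of $G_0$, the ideal $I=g_*\mathcal O(-G)$ then satisfies
$$Y'=\operatorname{Bl}_I Y,\qquad I\mathcal O_{Y'}=\mathcal O(-G),\qquad G\text{ is supported on the exceptional divisors.}\tag{4.1}$$

**Lemma 4.1.** *At every point $q\in Y'$ there are local coordinates that are pullbacks of meromorphic germs at $g(q)$.*

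*Proof.* Let $f_1,\dots,f_r$ generate $I$ on a coordinate neighborhood $D$ of $g(q)$. They embed $g^{-1}(D)$ in $D\times\mathbb P^{r-1}$. The coordinates of $D$ and suitable ratios $f_i/f_j$ therefore have differentials spanning the cotangent space at $q$. Choose three of these functions with independent differentials and subtract their values at $q$. ∎

Throughout the rest of this section, $\pi\colon X'\to Y$ is a modification of threefolds, $g\colon Y'\to Y$ is a tower, and $\varphi=g^{-1}\pi$.

### Shifts.

Let $H$ be a compact smooth surface in a threefold, and let $\Gamma=\bigcup\Gamma_i\subset H$ be an snc curve. The *shift* along $\Gamma_i$ is the blowup of the threefold along $\Gamma_i$. The strict transform of $H$ is isomorphic to $H$. We identify the two, so that shifts can be repeated.

Near $q\in H$, choose coordinates $(u,v,n)$ such that $H=\{n=0\}$ and the components of $\Gamma$ through $q$ are among $\{u=n=0\}$ and $\{v=n=0\}$. For an integer vector $a=(a_i)$, write $\gamma^a$ for the monomial in $u,v$ with exponent $a_i$ on the equation of each $\Gamma_i$ through $q$. After $a_i$ shifts along each $\Gamma_i$, performed in any order,
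$$(u,\ v,\ n/\gamma^a)\tag{4.2}$$
are coordinates at $q$ on the new threefold. Inequalities between exponent vectors are understood componentwise.

**Lemma 4.2.** *Let $H$ be a compact smooth surface embedded in both $X'$ and $Y'$, and let $\Gamma\subset H$ be an snc curve. Suppose that $H\setminus\Gamma\subset\Omega(\varphi)$ and that $\varphi$ is the identity on $H\setminus\Gamma$. Then, after finitely many shifts on the two sides, the isomorphism locus contains both $H$ and the preimage of $\Omega(\varphi)$.*

*Proof.* *Step 1: removing poles.* Fix $q\in H$ and coordinates $(u,v,n)$ on $X'$ as above. By continuity, $\pi$ and $g$ agree on $H$. Choose coordinates $z_1,z_2,z_3$ at $q\in Y'$ by Lemma 4.1. Each $\varphi^*z_k$ is then a meromorphic germ at $q\in X'$. Write it as $P/Q$ with $P,Q$ coprime.

Coprime germs remain coprime at nearby points, and $P/Q$ is holomorphic at the points of $H\setminus\Gamma$ near $q$. Hence $Q|_H$ vanishes only on $\Gamma$, and
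$$Q=\gamma^\alpha\varepsilon+nQ_1$$
with $\varepsilon$ a unit. Put $\zeta=z_k|_H$, regarded as a function of $u,v$. The germ $P-\zeta Q$ vanishes on $H$, so it equals $nR$ for a holomorphic $R$. Substituting $n=\gamma^c m$ with $c\ge\alpha$ gives
$$\frac PQ=\zeta+\frac{\gamma^{c-\alpha}mR}{\varepsilon+\gamma^{c-\alpha}mQ_1}.$$
This is holomorphic in $(u,v,m)$ at the origin.

Choose one $c$ that works for $k=1,2,3$. We obtain a holomorphic germ $\psi$ from the $(u,v,m)$-space to $(Y',q)$, which is the identity on $H$. It agrees with $\varphi$ near the points of $H\setminus\Gamma$. The identity theorem gives $g\psi=\pi$ in these coordinates, so $\psi$ represents $\varphi$.

*Step 2: the normal derivative.* Choose coordinates $(u',v',n')$ at $q\in Y'$ with $H=\{n'=0\}$, $u'|_H=u$ and $v'|_H=v$. Pulling back by $\psi$, we have
$$u'=u+mA,\qquad v'=v+mB,\qquad n'=mC\tag{4.3}$$
with $A,B,C$ holomorphic. Since $\psi$ is a local isomorphism along $H\setminus\Gamma$, the restriction $C|_H$ is a unit times a monomial $\gamma^\beta$.

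On $H\setminus\Gamma$, the derivative of $\varphi$ gives a nowhere vanishing section of $\operatorname{Hom}(N_{H/X'},N_{H/Y'})$. Locally this section is $(n'/n)|_H=C|_H/\gamma^c$. It is therefore meromorphic on all of $H$. Write its divisor as $\sum\delta_i\Gamma_i$. The integers $\delta_i$ do not depend on $q$, and $\beta=c+\delta$ on the components through $q$.

If $\delta_i\ne0$, then $\Gamma_i$ is disjoint from $\Omega(\varphi)$. Indeed, at a point of $H\cap\Omega(\varphi)$ the normal derivative is holomorphic and nonzero.

*Step 3: the shifts.* For each $i$, shift $X'$ along $\Gamma_i$ a total of $\max(-\delta_i,0)$ times, and shift $Y'$ a total of $\max(\delta_i,0)$ times. These centers miss the preimage of $\Omega(\varphi)$.

Then perform $M$ rounds, each consisting of one shift along every $\Gamma_i$, in the same order on both sides. These blowups are matched. Call the resulting map $\varphi_M$. Its isomorphism locus contains the preimage of $\Omega(\varphi)$, and the open sets $H\cap\Omega(\varphi_M)$ increase with $M$. Since $H$ is compact, it suffices to show that each $q\in H$ lies in one of them.

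Let $a$ and $b$ count the shifts on the two sides, so that $b=a+\delta$. For large $M$ we have $a-c\ge\beta$ and $a-c\ge1$. Put $n_1=n/\gamma^a$, so that $m=\gamma^{a-c}n_1$. Then (4.3) gives the following.

- If $u$ defines a component of $\Gamma$, then $u'$ is $u$ times a unit. The same holds for $v$.
- The germ $C$ is $\gamma^\beta$ times a unit. Thus $n'$ is a unit times $\gamma^{a-c+\beta}n_1=\gamma^bn_1$.

Let $\gamma'^b$ denote the corresponding monomial in $u',v'$. It follows that $n'/\gamma'^b$ is $n_1$ times a unit. In the coordinates (4.2) on both sides, $\varphi_M$ therefore has the form
$$(u,v,n_1)\longmapsto(u+n_1A_1,\ v+n_1B_1,\ n_1\varepsilon_1),$$
with $A_1,B_1$ holomorphic and $\varepsilon_1$ a unit. Its Jacobian at $q$ is nonzero. ∎

### An arbitrary common divisor.

**Proposition 4.3.** *Suppose that $\varphi$ is an isomorphism over $Y\setminus F$ for a finite set $F$. Let $H\subset Y'$ be a prime divisor that is not contained in $g^{-1}(F)$ and is smooth outside it. Then there are towers over $X'$ and $Y'$, with centers over $F$, after which the isomorphism locus contains the strict transform of $H$ and the preimage of $\Omega(\varphi)$.*

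*Proof.* Apply the canonical embedded resolution in (H) to $H\subset Y'$ and to its strict transform in $X'$. All centers lie over $F$. By canonicity, the two results are isomorphic over $\Omega(\varphi)$.

We now have two smooth surfaces and a bimeromorphic map between them, which is an isomorphism on their intersection with the current isomorphism locus. By (S), point blowups outside that locus make the surfaces isomorphic. Perform these blowups in the ambient threefolds. The strict transforms of the surfaces are then the required blown-up surfaces, which we identify and again call $H$.

Further point blowups make the preimage $\Gamma$ of $F$ in $H$ an snc curve, possibly empty. Perform these in both threefolds; they are matched. Lemma 4.2 now applies, and all of its shifts lie over $F$. ∎

## 5. Reduction to an algebraic neighborhood

Two further steps are needed. The first confines the disagreement to finitely many fibers. The second shows that a fiber is algebraic away from the exceptional divisors that leave it.

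### Removing the curves.

**Lemma 5.1.** *Let $f\colon X\to Y$ be a modification of threefolds that contracts a prime divisor onto a smooth connected curve $C$. Write*
$$I_C\mathcal O_X=\mathcal O(-E)\,J,$$
*where $E$ is an effective divisor and $V(J)$ has codimension at least two. Then $f(V(J))$ is finite.*

*Proof.* We have $f(V(J))\subset C$. If the assertion fails, then $f(V(J))=C$.

Choose a coordinate polydisc $D$ at a general point of $C$, with coordinates $(x,y,t)$ and $C\cap D=\{x=y=0\}$. We may assume that $f$ is an isomorphism over $D\setminus C$. We may also assume that no prime divisor, and no component of $V(J)$, maps to a point of $D$.

By Sard's theorem, choose a regular value $t_0$ of $t\circ f$ on $f^{-1}(D)$. Put
$$S=\{t=t_0\},\qquad S'=f^{-1}(S),\qquad \{p\}=S\cap C.$$
The surface $S'$ is smooth, and none of its components lies over $p$. Thus $S'\to S$ is a proper modification of smooth surfaces. Its fiber over $p$ has positive dimension.

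By (S), the ideal $I_C\mathcal O_{S'}$ is invertible, and hence so is $J\mathcal O_{S'}$. The zero set of the latter is $V(J)\cap f^{-1}(p)$. It is nonempty by assumption, and finite by our choice of $D$. An invertible ideal on a smooth surface cannot have such a zero set. ∎

**Proposition 5.2.** *Let $X\to Y$ be a modification of threefolds that is an isomorphism over a dense Zariski open set $U$. There are towers $X'\to X$ and $Y'\to Y$ avoiding $U$, and a finite set $F\subset Y\setminus U$, such that the induced map $X'\to Y'$ is holomorphic and is an isomorphism over $Y\setminus F$.*

*Proof.* Consider towers avoiding $U$ with a holomorphic induced map $f\colon X'\to Y'$, starting with the trivial ones. Let $e$ be the number of prime divisors of $X'$ that are contracted by $f$ and whose image *in $Y$* is a curve.

If $e=0$, take $F$ to be the image in $Y$ of the Jacobian divisor of $f$. Otherwise choose one of the $e$ divisors and let $C\subset Y'$ be its image. This is an irreducible curve disjoint from $U$.

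Make $C$ smooth by point blowups of $Y'$. After each one, principalize the pullback of the point's ideal on the source, so that the map remains holomorphic. Now blow up the strict transform of $C$. On the source, principalize the ideal $J$ of Lemma 5.1. The induced map is again holomorphic, and all centers avoid $U$.

Every new divisor on the source lies over a point of $Y$, so none is counted by $e$. Divisors that were not contracted remain uncontracted. The exceptional divisor over the strict transform of $C$ has a strict transform on the source. That divisor dominates a curve of $Y$, so it was already present on $X'$, where it was contracted onto $C$. It is no longer contracted. Hence $e$ has decreased, and we conclude by induction. ∎

### Truncation.

**Lemma 5.3.** *Let $g\colon Y'\to Y$ be a tower of threefolds and let $p\in Y$. For a sufficiently small coordinate ball $D$ centered at $p$, let $W$ be the complement in $g^{-1}(D)$ of the exceptional prime divisors not contained in $g^{-1}(p)$. Then $W$ is isomorphic to an open subset, in the classical topology, of a smooth projective threefold.*

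*Proof.* Take $I$ and $G$ as in (4.1), and let $\mathfrak m$ be the ideal of $p$. Every component of $G$ meeting $W$ lies over $p$, so the pullbacks of local sections of $\mathfrak m$ vanish on it. If $N$ exceeds all the coefficients of $G$, then
$$\mathfrak m^N\mathcal O_W\subset\mathcal O_W(-G)=I\mathcal O_W.$$

Put $K=I+\mathfrak m^N$ on $D$. Let $V\subset\operatorname{Bl}_KD$ be the open set on which $I$ generates the invertible pullback of $K$. The universal property of blowing up gives maps
$$W\longrightarrow V,\qquad V\longrightarrow\operatorname{Bl}_ID=g^{-1}(D).$$
Both are the identity over a dense open subset of $D$. They therefore identify $W$ with its preimage in $V$, which is open in $\operatorname{Bl}_KD$.

Regard $D$ as a ball in $\mathbb P^3$. Since $K$ contains $\mathfrak m^N$, it is generated by polynomials and extends to an algebraic ideal on $\mathbb P^3$ that is trivial away from $p$. Thus $W$ is an open subset of the smooth locus of the projective variety $\operatorname{Bl}_K\mathbb P^3$. Take a projective resolution of this variety that is an isomorphism over its smooth locus [Hir]. ∎

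## 6. Proofs of the main theorems

### Proof of Theorem 2.1.

By Lemma 3.2 we may assume that $\varphi\colon X\to Y$ is holomorphic. Apply Proposition 5.2 to obtain $X'$, a tower $g\colon Y'\to Y$, and a finite set $F\subset Y\setminus U$. Let $H_1,\dots,H_r$ be the exceptional prime divisors of $g$ whose images in $Y$ are curves.

Each $H_j$ is smooth outside the preimage of a finite subset of $Y\setminus U$. Indeed, it is smooth when first created. A later center either meets its strict transform in a finite set, or is a curve contained in it. In the second case the blowup leaves its smooth part unchanged. Enlarge $F$ so that all the $H_j$ are smooth outside $g^{-1}(F)$.

Apply Proposition 4.3 successively to $H_1,\dots,H_r$. Each application preserves the agreement already obtained. All centers lie over $F$, so they avoid $U$ and create no further exceptional divisors dominating curves of $Y$. Keep the same names for the resulting objects, and let $\Omega$ be the resulting isomorphism locus. Then
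$$B=Y'\setminus\Omega$$
is a compact analytic subset of $g^{-1}(F)$ that is disjoint from every $H_j$. By Lemma 3.2, applied with $\Omega$ in place of $U$, we may also assume that the induced map $f\colon X'\to Y'$ is holomorphic and is an isomorphism over $Y'\setminus B$.

Choose disjoint small balls around the points of $F$. For $p\in F$, put $B_p=B\cap g^{-1}(p)$ and let $W_p$ be the open set of Lemma 5.3. An exceptional divisor of $g$ that is not contained in $g^{-1}(p)$ is either some $H_j$ or lies over another point of $Y$. Hence $W_p\cap B=B_p$. Embed $W_p$ in a smooth projective threefold $P_p$. The compact analytic set $B_p$ is then a closed analytic subset of $P_p$.

Glue $f^{-1}(W_p)$ to $P_p\setminus B_p$ along $W_p\setminus B_p$. This gives a complex manifold $M_p$ with a map
$$M_p\longrightarrow P_p.$$
The map is separated and proper, as can be checked over $W_p$ and over $P_p\setminus B_p$. It is thus a modification of threefolds, and an isomorphism over $P_p\setminus B_p$.

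By Proposition 3.3 it has a roof avoiding $P_p\setminus B_p$. Every center in this roof is a compact submanifold lying over $B_p\subset W_p$. The same centers therefore define towers over $X'$ and $Y'$. These change nothing away from $B_p$, and make the induced map an isomorphism over $W_p$.

Do this for every $p\in F$. The induced map becomes an isomorphism over each $W_p$ and over $Y'\setminus B$, hence everywhere. All the new centers lie over $F$, so they avoid $U$. ∎

### Proof of Theorem 2.2.

Let $\Delta_1,\Delta_2$ be the blowups given by Lemma 3.1. Let $h$ be the function on $|\Sigma|$ that is linear on each cone of $\Sigma$ and equals $1$ on its primitive ray generators. Choose $T$ at least as large as the value of $h$ on every primitive ray generator of $\Delta_1$ and $\Delta_2$. The set $S$ of primitive lattice points of $|\Sigma|$ with $h\le T$ is finite and contains all these generators.

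Suppose that $v\in S$ does not generate a ray of $\Delta_i$. The smallest cone of $\Delta_i$ containing $v$ has generators $e_1,\dots,e_k$ with $k\ge2$. By smoothness, $v=\sum a_je_j$ with integers $a_j\ge1$. Since $h$ is linear and positive on this cone,
$$h(e_1+e_2)\le h(v)\le T.$$
Star subdivide $\Delta_i$ at the cone spanned by $e_1,e_2$. If this cone also belongs to the other complex, subdivide that complex too.

All ray generators remain in $S$, and their total number increases. Agreement on a cone $\sigma$ of $\Sigma$ is preserved: a center contained in $\sigma$ belongs to both complexes, and any other center leaves $\sigma$ unchanged. The process therefore stops, with $S$ as the set of ray generators on both sides.

For two smooth fans with the same support, first use (DP) to make one refine the other. Toric varieties whose fans have the same rays are isomorphic in codimension one. ∎

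## 7. Comments and acknowledgements

### Comments.

The divisors deleted in Lemma 5.3 are where transcendental moduli occur. For example, blow up the line $x=y=0$ in a small polydisc with coordinates $(x,y,t)$. Then blow up the five sections
$$y/x=0,\quad 1,\quad\infty,\quad 3+t,\quad 4+e^t$$
of the exceptional divisor. Two of their cross-ratios are algebraically independent functions of $t$. This is the obstruction in Whitney's example of a non-algebraic analytic germ [Whi]. Replacing $I$ by $I+\mathfrak m^N$ discards all but finitely many terms of these functions. Proposition 4.3 ensures that nothing needed for the factorization is lost.

The roof we construct is not canonical. Dimension three enters through (C) and (TZ), and also through the factorization theory of surfaces used in Sections 4 and 5. Theorem 2.2 falls short of Oda's conjecture in dimensions four and higher: the two fans have the same rays, but may have different cones.

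### Acknowledgements.

The projective input is due to Cutkosky and to Tschinkel and Zhang. Matched blowups are the geometric counterpart of the synchronized subdivisions of [TZ]. Shifts are classical elementary modifications, whose toric form appears in [TZ]. Dominating each model by a tower over the other, as in Proposition 3.3, is a device from [AKMW]. Reducing to surfaces at the general point of a curve goes back to Zariski and Abhyankar. Truncation by a power of the maximal ideal is familiar from work of Samuel, Hironaka and Artin on the algebraization of isolated singularities.
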